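# Which metric spaces embed into information distance?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hutter asked whether algorithmic information distance is universal for some natural class of metric spaces. We show that every finite metric whose nonzero distances lie within a factor 2 of each other embeds isometrically up to scale, and that 2 is optimal. We show that a normed space embeds with exactly the distortion it needs in $\ell_1$. We show that some $n$-point metrics need distortion $(\log n)^{1/2-o(1)}$, also in normalized information distance and in Shannon's entropy metric. For linear embeddings we prove the lower bound $(\log n)^{1-o(1)}$, whose exponent is optimal. This last bound also holds for the rank metric over every field and for all CAT(0) spaces.

## 1. Introduction

Let $K$ be prefix Kolmogorov complexity and $E(x,y)=\max\{K(x|y),K(y|x)\}$. The *information distance* [1] between distinct strings is $d_K(x,y)=E(x,y)+c$, where the constant $c$ makes it a metric. Its normalized form
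$$\mathrm{NID}(x,y)=E(x,y)/\max\{K(x),K(y)\}$$
underlies clustering by compression [2].

Following Hutter [3], a metric space $(M,\rho)$ *scale-embeds* if there are maps $f_s:M\to\{0,1\}^*$ with
$$d_K(f_su,f_sv)=s\rho(u,v)+O(\log s).$$
His "grand" problem [3, Open Problem 12] asks for which natural classes of metric spaces this is always possible. He also proposes allowing distortion [3, §7].

Call a pseudometric $d$ on a finite set an *information metric* if
$$d(u,v)=\lim_j d_K(f_ju,f_jv)/s_j$$
for some maps $f_j$ and reals $s_j\to\infty$. The lengths of the strings are unrestricted. For a finite metric space $(M,\rho)$ define:

- $c_K(M)$, the infimum of those $D$ for which some information metric satisfies $\rho\le d\le D\rho$;
- $c_1(M)$, the least distortion of an embedding of $M$ into $\ell_1$.

For infinite $M$, take suprema over finite subsets. Let $D_K(n)$ be the supremum of $c_K(M)$ over all $n$-point spaces.

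### Previous results

Hutter [3] proved that finite subsets of $\ell_1$, all five-point metrics and the graph $K_{3,3}$ scale-embed. Using computer-solved linear programs, he showed that $K_{3,3}$ minus an edge does not. Hou [4] embedded all complete bipartite graphs and deduced that no power of $d_K$ is Euclidean. Both papers also exclude some infinite spaces by counting arguments, which do not restrict their finite subsets.

Bourgain's theorem [5] and Hutter's $\ell_1$ embedding give $D_K(n)=O(\log n)$. To my knowledge, the only lower bound was the constant coming from Hutter's six-point example. In particular, it was open whether all finite metrics embed with bounded distortion.

### New results

**Theorem 1 (sharp universality).**

(a) Every finite metric space whose largest distance is at most twice its smallest nonzero distance scale-embeds.

(b) For every $\varepsilon>0$, some six-point metric with nonzero distances in $[1,2+\varepsilon]$ is not an information metric.

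(c) Let $\nu$ be any finite symmetric matrix with off-diagonal entries in $[\frac12,1]$. There are strings $x_v$ of length $s+O(1)$ with $\mathrm{NID}(x_u,x_v)=\nu_{uv}+O(\frac{\log s}{s})$ for all $u\ne v$.

Part (a) covers every graph of diameter two. Since a uniformly random $n$-point metric of diameter at most 2 has minimum distance $1-o(1)$ with high probability [6], it also shows that a typical metric space has $c_K=1+o(1)$.

**Theorem 2 (normed spaces).** Every real normed space $X$ satisfies $c_K(X)=c_1(X)$.

Thus all finite subsets of $X$ scale-embed if and only if they all embed isometrically into $\ell_1$. The classical values of $c_1$ give $c_K(\ell_p^k)\asymp k^{1/2-1/p}$ for $2\le p\le\infty$.

**Theorem 3 (worst-case distortion).** $D_K(n)\ge(\log n)^{1/2-o(1)}$. The same worst-case lower bound holds for ordinary bi-Lipschitz embeddings into $d_K$, into NID, and into the entropy metric $H(X|Y)+H(Y|X)$.

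A *linear information metric* has the form
$$d(u,v)=\dim(W_u+W_v)-\min\{\dim W_u,\dim W_v\},$$
where the $W_v$ are subspaces of a finite-dimensional vector space over some field. Such metrics arise when the strings are linear functions of one random string, as in the embeddings of [3], [4] and Theorem 1. Taking $W_v$ to be the graph of a matrix $A_v$ gives the rank metric $\operatorname{rank}(A_u-A_v)$.

**Theorem 4 (optimal exponent for linear embeddings).** There are $n$-point metric spaces that need distortion $(\log n)^{1-o(1)}$ in every linear information metric and in every CAT(0) space.

For CAT(0) spaces, the best earlier bound I know is $\Omega(\sqrt{\log n/\log\log n})$, from Eskenazis, Mendel and Naor [7]. For unrestricted embeddings into $d_K$, I do not close the gap between the exponents $\frac12$ and $1$.

## 2. The submodular function behind an information metric

A *submodular diversity* on a set $V$ is a function $g$ on nonempty finite subsets of $V$ that vanishes on singletons, is monotone under inclusion, and satisfies
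$$g(A\cup B)+g(A\cap B)\le g(A)+g(B)\qquad\text{whenever }A\cap B\neq\emptyset .$$
The term "diversity" is due to Bryant and Tupper [8]; compare also [9]. The class is closed under nonnegative combinations, pointwise limits, and pullbacks $A\mapsto g(\pi(A))$ along arbitrary maps $\pi$.

Write $g(A|B)=g(A\cup B)-g(B)$, and omit braces around lists of points. We use three facts.

**(G1)** If $\emptyset\ne B\subseteq B'$, then $0\le g(A|B')\le g(A|B)$.

Apply submodularity to $A\cup B$ and $B'$, and use monotonicity.

**(G2)** The function $g(u,v)$ is a pseudometric, and
$$|g(u_1,\dots,u_r)-g(v_1,\dots,v_r)|\le\sum_i g(u_i,v_i).$$

By (G1), adding $v$ to a set containing $u$ increases $g$ by at most $g(u,v)$. This gives the displayed bound, and also $g(u,w)\le g(u,v,w)\le g(u,v)+g(v,w)$.

**(G3)** If $g(u,w)=g(u,v)+g(v,w)$, then $g(v|B)=0$ for every $B$ containing $u$ and $w$.

Indeed, the last chain of inequalities gives $g(v|u,w)=0$, and (G1) applies.

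**Lemma 5.** Every information metric $d$ on a finite set $V$ satisfies $d(u,v)=g(u,v)$ for some submodular diversity $g$.

*Proof.* Suppress the index $j$ and write $x_A=(fv)_{v\in A}$. For nonempty $B$ we have $K(x_A|x_B)=O(s)$. We use the conditional chain rule [10]:
$$K(a,b|z)=K(a|z)+K(b\,|\,a,K(a|z),z)+O(1).$$
Removing an integer of size $O(s)$ from a condition costs $O(\log s)$. So, for $\emptyset\ne B\subseteq A$,
$$K(x_V|x_B)=K(x_A|x_B)+K(x_V|x_A)+O(\log s),$$
however long the strings are.

Pass to a subsequence on which $h(A)=-\lim K(x_V|x_A)/s$ exists for all nonempty $A$. Then
$$h(A\cup B)-h(B)=\lim K(x_A|x_B)/s.$$
This quantity is nonnegative and does not increase when $B$ grows. Hence $h$ is monotone, and submodular on intersecting pairs.

The function $A\mapsto\max_{v\in A}(-h(v))$ has the same two properties. Therefore
$$g(A)=h(A)-\min_{v\in A}h(v)$$
is a submodular diversity, and $g(u,v)=\lim E(fu,fv)/s=d(u,v)$. ∎

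Taking $h(A)=H(X_A)$ shows that $\max\{H(X_u|X_v),H(X_v|X_u)\}$ also comes from a submodular diversity, for any discrete random variables of finite entropy.

## 3. Proof of Theorem 1

The next lemma is a version of the standard passage from ranks to complexities [11].

**Lemma 6.** Let $V$ be finite. For finitely many $t$, let $\lambda_t\ge0$ be real and let $(A^t_v)_{v\in V}$ be $r\times r$ matrices over $\mathbb F_2$. Put
$$\rho(u,v)=\sum_t\lambda_t\operatorname{rank}(A^t_u-A^t_v).$$
For each $s$ there are strings $x_v$ of length $sr\sum_t\lambda_t+O(1)$ such that
$$K(x_v)=|x_v|+O(\log s),\qquad K(x_u|x_v)=s\rho(u,v)+O(\log s).$$

*Proof.* Fix an infinite sequence $\omega$ with $K(\omega_{1:l})\ge l-O(1)$ for all $l$. We build the strings in stages. At stage $s$, for each $t$ in turn, do the following $\lfloor s\lambda_t\rfloor-\lfloor(s-1)\lambda_t\rfloor$ times: read the next $2r$ bits of $\omega$ as a pair $(a,b)$ of vectors, and append $a+A_v^tb$ to $x_v$ for every $v$.

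Let $w$ be the prefix of $\omega$ read in the first $s$ stages. The schedule of these stages is determined by $s$ and, for each $t$, the largest fraction not exceeding $\lambda_t$ with denominator at most $s$. So $x_v=L_vw$ for linear maps $L_v$ of complexity $O(\log s)$.

Every linear map $L$ of complexity $O(\log s)$ satisfies $K(Lw)=\operatorname{rank}L+O(\log s)$. For the upper bound, give the index of $Lw$ in the image of $L$. For the lower bound, note that $L$, $Lw$ and $|w|-\operatorname{rank}L$ further bits determine $w$.

A block of type $t$ contributes $r$ to the rank of $L_v$, and $r+\operatorname{rank}(A_u^t-A_v^t)$ to the rank of $(L_u,L_v)$. Now apply $K(x_u|x_v)=K(x_u,x_v)-K(x_v)+O(\log s)$. ∎

The strings extend one another as $s$ grows, so this is a sequence-embedding in Hutter's stronger sense. A cut metric is a rank metric of $1\times1$ matrices, and finite $\ell_1$ metrics are nonnegative combinations of cut metrics. So we recover $c_K\le c_1$.

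The next construction uses the Fock representation of a Clifford algebra. It is related in spirit to the exponentially large linear schemes for arbitrary predicates in [12].

**Lemma 7.** Let $\rho$ be a metric on $\{1,\dots,n\}$ with nonzero values in $\{1,2\}$. There are $2^n\times2^n$ matrices $A_v$ over $\mathbb F_2$ with
$$\operatorname{rank}(A_u-A_v)=2^{n-1}\rho(u,v).$$

*Proof.* Work on the space $\mathbb F_2[z_1,\dots,z_n]/(z_1^2,\dots,z_n^2)$. Let $z_i$ act by multiplication. Let $\partial_i$ delete $z_i$ from each monomial containing it and send the other monomials to zero.

These operators square to zero and satisfy $z_i\partial_i+\partial_iz_i=I$. All other pairs commute. Since the characteristic is 2, an operator $T=\sum_i\alpha_iz_i+\sum_i\beta_i\partial_i$ satisfies
$$T^2=\Big(\sum_i\alpha_i\beta_i\Big)I,\qquad T\partial_u+\partial_uT=\alpha_uI .$$

Define
$$A_v=z_v+\sum_{i<v:\ \rho(i,v)=2}\partial_i .$$
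For $u<v$ let $T=A_u-A_v$. Then $\alpha=e_u+e_v$ and $\beta_v=0$, while $\beta_u=1$ exactly when $\rho(u,v)=2$.

If $\rho(u,v)=2$, then $T^2=I$, so $T$ has rank $2^n$. If $\rho(u,v)=1$, then $T^2=0$ gives $\operatorname{rank}T\le2^{n-1}$, and $T\partial_u+\partial_uT=I$ gives the reverse inequality. ∎

*Proof of Theorem 1.* (a) Up to a scale factor, the metric lies in the cube $[1,2]^{\binom n2}$. It is therefore a nonnegative combination of $\{1,2\}$-valued metrics. Apply Lemmas 7 and 6.

(c) Write $2\nu=\sum_tp_t\rho_t$ off the diagonal, as a convex combination of $\{1,2\}$-valued metrics. Apply the two lemmas with $r=2^n$ and $\lambda_t=2^{-n}p_t$. This gives $K(x_v)=s+O(\log s)$ and $K(x_u|x_v)=s\nu_{uv}+O(\log s)$.

(b) We may assume $\varepsilon\le1$. Take two groups of points, $\{a,c_1,c_2\}$ and $\{z,b_1,b_2\}$. Let distances be 2 within a group and 1 between groups, except that $\rho(a,z)=2+\varepsilon$. This is a metric, since every two-step route from $a$ to $z$ has length 3.

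Suppose it comes from a submodular diversity $g$. Start with $\{a,c_1\}$ and add the remaining points in this order:

1. $b_1$ and $b_2$, each of which lies between $a$ and $c_1$;
2. $c_2$, which lies between $b_1$ and $b_2$;
3. $z$, which lies between $c_1$ and $c_2$.

By (G3), no step changes the value of $g$. So the whole set has value $2<g(a,z)$, contradicting monotonicity. Lemma 5 finishes the proof. ∎

The case $\varepsilon=1$ is Hutter's six-point example, here proved without a computer.

## 4. Proof of Theorem 2

For a translation-invariant $g$ on an abelian group, write $|v|_g=g(0,v)$. This function is even and subadditive. The following rigidity statement is the main step in Theorems 2 and 3.

**Proposition 8.** Let $g$ be a submodular diversity on a real vector space, with $g(\lambda A+b)=\lambda g(A)$ for all $\lambda>0$ and all vectors $b$. Then:

(i) $g(A+\{0,v\})=g(A)+|v|_g$ for all $A$ and $v$.

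(ii) If two finite families of vectors satisfy $\sum_i|\xi(v_i)|\le\sum_j|\xi(w_j)|$ for every linear functional $\xi$, then $\sum_i|v_i|_g\le\sum_j|w_j|_g$.

*Proof.* Homogeneity makes distances additive along segments. By (G3), adding a point on a segment between two points of a set does not change the value of $g$. Every point of the convex hull is reached by finitely many such additions. Together with monotonicity and (G1), this gives
$$B\subseteq\operatorname{conv}B'\quad\Longrightarrow\quad g(B)\le g(B')\ \text{ and }\ g(C|B')\le g(C|B)\ \text{ for all }C. \tag{1}$$

(i) Let $A=\{x_1,\dots,x_r\}$. For $\mathbf t\in[0,\infty)^r$ put
$$B(\mathbf t)=A\cup\{x_i+t_iv:1\le i\le r\},\qquad \Phi(\mathbf t)=g\big(A-v\,\big|\,B(\mathbf t)\big).$$
We claim that $\Phi$ is constant.

Fix all coordinates except $t=t_j$. Write
$$p_t=x_j+tv,\qquad B_t=B(\mathbf t),\qquad \tilde B_t=B_t\cup(A-v).$$
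Put $F(t)=g(B_t)$ and $\tilde F(t)=g(\tilde B_t)$, so that $\Phi=\tilde F-F$. Both functions are Lipschitz by (G2).

For $\delta>0$, the point $p_t$ lies on the segment $[x_j,p_{t+\delta}]$. Hence
$$F(t+\delta)-F(t)=g(p_{t+\delta}|B_t),\qquad \tilde F(t+\delta)-\tilde F(t)=g(p_{t+\delta}|\tilde B_t).$$
By (G1), $\tilde F'\le F'$ almost everywhere.

For the reverse inequality, fix $t>0$. Let $\psi$ be the homothety with centre $p_t$ and ratio $\lambda=1+1/t$. Since $p_t\in B_t$ and $\lambda>1$, the convex hull of $\psi(B_t)$ contains $B_t$. It also contains $A-v$, because
$$\psi\Big(\frac{tx_i+x_j}{1+t}\Big)=x_i-v .$$
So $\tilde B_t\subseteq\operatorname{conv}\psi(B_t)$. Also $\psi(p_{t+\delta})=p_{t+\lambda\delta}$. By (1) and the invariance of $g$,
$$\begin{aligned}
\tilde F(t+\lambda\delta)-\tilde F(t)&=g\big(\psi(p_{t+\delta})\,\big|\,\tilde B_t\big)\\
&\ge g\big(\psi(p_{t+\delta})\,\big|\,\psi(B_t)\big)=\lambda\big(F(t+\delta)-F(t)\big).
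\end{aligned}$$
Dividing by $\lambda\delta$ and letting $\delta\to0$ gives $\tilde F'\ge F'$ almost everywhere. So $\tilde F-F$ is constant on $[0,\infty)$. This holds for each coordinate, which proves the claim.

Now let $\phi(t)=g(A+\{0,tv\})$. By (1) and translation invariance,
$$\Phi(t,\dots,t)=\phi(t+1)-\phi(t).$$
Therefore $\phi(l)-\phi(0)=l(\phi(1)-\phi(0))$ for every positive integer $l$. On the other hand, (G2) gives
$$\phi(l)/l=g(A/l+\{0,v\})\longrightarrow|v|_g .$$
Hence $\phi(1)-\phi(0)=|v|_g$, which is (i).

(ii) By (i) and induction, the Minkowski sum $\sum_i\{-v_i,v_i\}$ has value $2\sum_i|v_i|_g$. Its convex hull has support function $\xi\mapsto\sum_i|\xi(v_i)|$. The hypothesis thus says that this sum lies in the convex hull of $\sum_j\{-w_j,w_j\}$. Apply (1). ∎

To obtain invariance we use the Markov–Kakutani theorem: commuting continuous affine self-maps of a nonempty compact convex set in a locally convex space have a common fixed point. Sets of diversities carry the topology of pointwise convergence.

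*Proof of Theorem 2.* We already have $c_K(X)\le c_1(X)$. Let $D>c_K(X)$, and let $\mathcal C$ be the set of submodular diversities on $X$ satisfying
$$\|u-v\|\le g(u,v)\le D\|u-v\|.$$
These constraints force $0\le g(A)\le D|A|\operatorname{diam}A$. By Lemma 5 they can be met on each finite subset of $X$. By Tychonoff's theorem, $\mathcal C$ is nonempty and compact. It is also convex.

Markov–Kakutani shows that $\mathcal C$ has translation-invariant elements. They form a compact convex set preserved by the commuting maps $g\mapsto g(\lambda\,\cdot)/\lambda$. A second application gives $g\in\mathcal C$ satisfying the hypothesis of Proposition 8.

It remains to show that $|u-v|_g$ is an $\ell_1$ metric on each finite $V\subset X$. This is the classical separation argument of Lindenstrauss and Pełczyński [13]. The $\ell_1$ pseudometrics on $V$ form a closed convex cone that contains $|\xi(u-v)|$ for every linear functional $\xi$. If $|u-v|_g$ were outside this cone, there would be reals $c_{uv}$ with
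$$\sum c_{uv}|\xi(u-v)|\ge0\ \text{ for all }\xi,\qquad \sum c_{uv}|u-v|_g<0 .$$
Split the vectors $|c_{uv}|(u-v)$ into two families according to the sign of $c_{uv}$. These families contradict Proposition 8(ii). Hence $c_1(X)\le D$. ∎

## 5. Proof of Theorem 3

We use compactness to get a discrete inequality in one fixed dimension $m$, and then iterate it. The inequality is a form of the metric cotype 2 inequality of Mendel and Naor [14]. From now on, $\varepsilon$ denotes a uniformly random vector in $\{\pm1\}^m$.

**Lemma 9.** For every $m$ there is an even positive integer $R$ with the following property. For every translation-invariant submodular diversity $g$ on an abelian group, and all elements $v_1,\dots,v_m$,
$$\frac1m\sum_{i=1}^m|Rv_i|_g\le\frac{2R}{\sqrt m}\;\mathbb E\,\Big|\sum_i\varepsilon_iv_i\Big|_g . \tag{2}$$

*Proof.* By pulling back, it suffices to treat $\mathbb Z^m$ with $v_i=e_i$. Suppose that for each $j\ge2$, some $g_j$ violates (2) with $R=R_j=(j^2)!$.

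Each $2e_i$ is a difference of two sign vectors. So a violation forces $\mathbb E|\varepsilon|_{g_j}>0$, and we normalize this mean to 1. Then each sign vector has length at most $2^m$, and
$$|v|_{g_j}\le2^m\|v\|_1\quad(v\in2\mathbb Z^m),\qquad \sum_i\frac{|R_je_i|_{g_j}}{R_j}>2\sqrt m. \tag{3}$$

For $x\in\mathbb R^m$ let $[x]=2\lfloor x/2\rfloor$, taken coordinatewise. Define
$$g(A)=\lim_j g_j([jA])/j$$
along a fixed free ultrafilter. By (3) and (G2) the limit is finite, so $g$ is a submodular diversity on $\mathbb R^m$. It is translation-invariant, because $[j(a+b)]-[ja]-[jb]$ is a bounded vector in $2\mathbb Z^m$.

Fix $t>0$ and let $r=2\lfloor jt/2\rfloor$. For large $j$, the integer $r$ is positive and divides $R_j$. Subadditivity gives
$$|re_i|_{g_j}\ge\frac r{R_j}|R_je_i|_{g_j},\qquad \mathbb E|r\varepsilon|_{g_j}\le r .$$
Moreover $[jte_i]=re_i$, and $[jt\varepsilon]-r\varepsilon$ is a bounded vector in $2\mathbb Z^m$. Passing to the limit,
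$$\sum_i|te_i|_g\ge2t\sqrt m,\qquad \mathbb E|t\varepsilon|_g\le t\qquad\text{for all }t>0. \tag{4}$$

The translation-invariant submodular diversities satisfying (4) therefore form a nonempty closed convex set. It is compact, because (4) implies $|v|_g\le2^m\|v\|_\infty$. It is preserved by the maps $g\mapsto g(\lambda\,\cdot)/\lambda$. By Markov–Kakutani, we may assume that $g$ is also homogeneous.

The Cauchy–Schwarz and Khintchine inequalities give
$$\sum_i|\xi_i|\le\sqrt m\,\|\xi\|_2\le\sqrt{3m}\;\mathbb E|\langle\xi,\varepsilon\rangle|\qquad(\xi\in\mathbb R^m).$$
By Proposition 8(ii), $\sum_i|e_i|_g\le\sqrt{3m}\,\mathbb E|\varepsilon|_g\le\sqrt{3m}$. This contradicts (4). ∎

*Proof of Theorem 3.* Fix $m>4$ and its integer $R$ from Lemma 9. For $L\ge1$ put $k=m^L$. Let
$$M_L=(\mathbb Z/2R^L\mathbb Z)^k,$$
where the distance $\rho$ is the maximum of the cyclic distances in the coordinates.

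Suppose a submodular diversity satisfies $\rho(u,v)\le g(u,v)\le D\rho(u,v)$. By averaging over translations, we may assume that $g$ is translation-invariant.

For $0\le j\le L$, let $w_j$ be uniform among the vectors in $\{0,\pm1\}^k$ with exactly $m^j$ nonzero entries. Put
$$a_j=\mathbb E\,|R^{L-j}w_j|_g .$$
Split the support of $w_{j+1}$ uniformly at random into $m$ equal parts, and let $v_1,\dots,v_m$ be the restrictions of $w_{j+1}$ to these parts. Each $v_i$ has the law of $w_j$, and $\sum_i\varepsilon_iv_i$ has the law of $w_{j+1}$. Applying (2) to the vectors $R^{L-j-1}v_i$ and taking expectations gives
$$a_j\le\frac{2R}{\sqrt m}\,a_{j+1}.$$
Since $a_0\ge R^L$ and $a_L\le D$, we get $D\ge(\sqrt m/2)^L$. By Lemma 5,
$$c_K(M_L)\ge(\sqrt m/2)^L,\qquad\text{while}\qquad \log_2|M_L|=m^L(1+L\log_2R).$$

Given $n$, take the largest $L$ with $|M_L|\le n$ and add extra points. Then $\log\log n=L\log m+O_m(\log L)$, so
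$$\liminf_{n\to\infty}\frac{\log D_K(n)}{\log\log n}\ge\frac12-\frac1{\log_2m}.$$
Since $m$ is arbitrary, the bound on $D_K(n)$ follows.

*Entropy.* The argument used only the diversity $g$. By the remark after Lemma 5, it applies to $\max\{H(X|Y),H(Y|X)\}$. This is within a factor 2 of the entropy metric.

*Ordinary embeddings.* Let $M$ be finite and $o\in M$. Form $M^\eta$ by attaching two new points $o'$ and $o''$ to $o$, by edges of lengths $\eta$ and $1/\eta$. Let $d$ be $d_K$ or NID. Suppose that for arbitrarily small $\eta$, there are an injection $f$ on $M^\eta$ and a scale $\tau>0$ with
$$\tau\rho(u,v)\le d(fu,fv)\le D\tau\rho(u,v)\qquad(u\ne v).$$
We show that $c_K(M)\le D$. This transfers the lower bound at the cost of two extra points.

If $d=d_K$, then $1\le E(fo,fo')\le D\tau\eta$. So $\tau\to\infty$ as $\eta\to0$. A subsequential limit of $d_K/\tau$ on $M$ is the required information metric.

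If $d=\mathrm{NID}$, then $d$ is bounded, so the pair $o,o''$ gives $\tau=O(\eta)$. Hence NID is $O(\eta)$ between distinct strings of $f(M\cup\{o'\})$. Since $E\ge1$,
$$|K(x)-K(y)|\le E(x,y)+O(1)=O(E(x,y)).$$
So all these strings have complexity $(1+O(\eta))\kappa$, where $\kappa=K(fo)$. Between them, $E=(1+O(\eta))\,\kappa\cdot\mathrm{NID}$. The previous paragraph now applies with scale $\kappa\tau$. ∎

## 6. Proof of Theorem 4

We use the following known result [15, 16]. For a finite-dimensional vector space over any field, the orthoscheme complex of its lattice of subspaces is CAT(0). Its vertices are the subspaces, and the coordinate subspaces of any basis span an isometrically embedded Euclidean unit cube.

Any two subspaces $U,W$ are coordinate subspaces for a common basis. So their distance $\sigma$ in this complex satisfies $\sigma^2=\dim(U+W)-\dim(U\cap W)$. Thus, for every linear information metric $d$, there is a map into a CAT(0) space with
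$$d\le\sigma^2\le2d. \tag{5}$$

Fix an even $R\ge2$. Put $m=R^2$ and $H=(\mathbb Z/2R\mathbb Z)^m$. Call the ordered pairs $(x,x+\varepsilon)$ *short* and the ordered pairs $(x,x+Re_i)$ *long*. We abbreviate "root mean square" to rms.

The next lemma is due to Eskenazis, Mendel and Naor [7]. We include their argument for completeness.

**Lemma 10.** For any map $f$ from $H$ to a CAT(0) space $(Y,\sigma)$, the rms image distance of long pairs is at most 3 times that of short pairs.

*Proof.* Put $f_m=f$, and let $f_{i-1}(y)$ be the midpoint of $f_i(y+e_i)$ and $f_i(y-e_i)$. Write $\varepsilon^{(i)}=(\varepsilon_1,\dots,\varepsilon_i,0,\dots,0)$. For uniform $x\in H$, define
$$b_i^2=\mathbb E\,\sigma\big(f(x),f_i(x+\varepsilon^{(i)})\big)^2,\qquad \delta_i^2=\mathbb E\,\sigma\big(f_i(x),f_i(x+2e_i)\big)^2 .$$
The CAT(0) midpoint inequality
$$\sigma(z,\mathrm{mid}(p,q))^2+\tfrac14\sigma(p,q)^2\le\tfrac12\sigma(z,p)^2+\tfrac12\sigma(z,q)^2$$
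gives $b_{i-1}^2+\delta_i^2/4\le b_i^2$. So $b_i\le b_m$ and $\sum_i\delta_i^2\le4b_m^2$.

Go from $f(x)$ to $f_i(x+\varepsilon^{(i)})$, take $R/2$ steps of $2e_i$ in the argument of $f_i$, and then go to $f(x+Re_i)$. By Minkowski's inequality, long pairs in direction $i$ have rms distance at most $2b_m+R\delta_i/2$. The rms of this bound over $i$ is at most $2b_m+Rb_m/\sqrt m=3b_m$. ∎

We now amplify this inequality by random composition. The construction adapts the gap amplification that Braverman, Garg and Schvartzman [17] used for network coding. Put $\Delta=2^{m+1}+2m$.

**Lemma 11.** For each $j\ge0$ there are a finite multigraph $G_j$ and a nonempty set $P_j$ of ordered vertex pairs, called demands, such that:

1. At each vertex, the degree plus the number of incident demands is at most $\Delta$.
2. The ends of each demand are at graph distance at least $R^j$.
3. If a map into a CAT(0) space gives each edge length at most 1, then the rms image distance of the demands is at most $13^j$.
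4. $\log|G_j|\le C_RR^j$, where $C_R$ depends only on $R$.

*Proof.* Let $G_0$ be a single edge, with its ends as the only demand. Suppose $G_j$ is given. Let $S$ be the set of short pairs of $H$, and put
$$\Lambda=R^{j+1},\qquad T=\Delta^{\Lambda+2},\qquad Q=2T^2 .$$

**Construction.** Take $Q|P_j|$ copies of the vertex set $H$, with no edges, and $Q|S|$ copies of $G_j$. The total number of short pairs equals the total number of old demands. Match them by a uniformly random bijection. When a short pair $(x,y)$ is matched to an old demand $(a,b)$, add the edges $xa$ and $yb$.

This defines $G_{j+1}$. Its demands will be some of the long pairs, and the old demands are discarded. Property 1 holds because each vertex of $H$ lies in $2^{m+1}$ short pairs and $2m$ long pairs, and each old demand has been replaced by one edge at each of its ends.

**Distances.** Fix a long pair $(x,y)$ in a copy of $H$. Explore the ball of radius $\Lambda$ around $x$, revealing the partner of every short pair or old demand incident to a visited vertex. At most $T$ partners are revealed.

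Call a copy *touched* if it contains $x$ or takes part in a revealed match. Before each revelation, at most $T$ copies are touched. There are at least $Q$ copies of each kind, and all pairs in an untouched copy are still available as partners. So the next partner lies in a touched copy with probability at most $T/Q$.

Hence, with probability at least $1-T^2/Q=\frac12$, every revelation reaches a new copy. In that event, the touched copies and revealed matches form a tree, rooted at the copy containing $x$.

We claim that $x$ and $y$ are then at distance at least $\Lambda$. A shorter path would lie in the subgraph formed by the touched copies and revealed matches. In this subgraph, add an edge of length $R^j$ for every short pair and every old demand. This can only decrease distances.

Consider a non-root leaf copy. It is attached to its parent by two edges. Their two ends in the leaf are at distance at least $R^j$ within the leaf: this is clear for a copy of $H$, and follows from property 2 for a copy of $G_j$. Their two ends in the parent are already joined by an edge of length $R^j$. So deleting the leaf changes no distance among the remaining vertices.

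Repeat until only the root remains. There, every edge has length $R^j$, and at least $R$ edges are needed to get from $x$ to $y$. This proves the claim.

Thus, for some matching, at least half of all long pairs have distance at least $\Lambda$. Fix such a matching and let $P_{j+1}$ consist of those pairs. This gives property 2.

**Image distances.** Consider a map into a CAT(0) space that gives every edge of $G_{j+1}$ length at most 1. By induction and Minkowski's inequality, the rms distance over all short pairs is at most $2+13^j$. By Lemma 10, the rms distance over all long pairs is at most $3(2+13^j)$. Over $P_{j+1}$ it is therefore at most
$$3\sqrt2\,(2+13^j)\le13^{j+1}.$$
This is property 3.

**Size.** Since $|P_j|\le\Delta|G_j|$, we have $|G_{j+1}|\le Q(\Delta|H|+|S|)\,|G_j|$. So
$$\log|G_{j+1}|\le\log|G_j|+O_R(R^{j+1}).$$
Summing over $j$ gives property 4. ∎

*Proof of Theorem 4.* Give $G_L$ the metric $\rho=\min\{\text{graph distance},R^L\}$. Edges have length 1 and demands have length $R^L$. By property 3, every embedding into a CAT(0) space has distortion at least $(R/13)^L$.

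Suppose a linear information metric satisfies $\tau\rho\le d\le D\tau\rho$. By (5), $\sigma^2\le2D\tau$ on edges and $\sigma^2\ge\tau R^L$ on demands. Property 3, after rescaling, gives $R^L\le2D\cdot169^L$.

In both cases the distortion is at least $\frac12(R/169)^L$. Given $n$, take the largest $L$ with $C_RR^L\le\log n$ and add extra points. The resulting $n$-point space needs distortion
$$\Omega_R\Big((\log n)^{1-\log169/\log R}\Big).$$
Since $R$ is an arbitrary even integer, the theorem follows. ∎

## References

[1] C. Bennett, P. Gács, M. Li, P. Vitányi, W. Zurek. Information distance. *IEEE Trans. Inf. Theory* 44 (1998).

[2] M. Li, X. Chen, X. Li, B. Ma, P. Vitányi. The similarity metric. *IEEE Trans. Inf. Theory* 50 (2004).

[3] M. Hutter. Properties of algorithmic information distance. arXiv:2507.21988 (2025).

[4] F. Hou. Complete bipartite embeddings, lattice non-embeddability, and non-Euclidean powers of information distance. arXiv:2609.38919 (2026).

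[5] J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.* 52 (1985).

[6] G. Kozma, T. Meyerovitch, R. Peled, W. Samotij. What does a typical metric space look like? arXiv:2104.01689 (2021).

[7] A. Eskenazis, M. Mendel, A. Naor. Nonpositive curvature is not coarsely universal. *Invent. Math.* 217 (2019).

[8] D. Bryant, P. Tupper. Hyperconvexity and tight-span theory for diversities. *Adv. Math.* 231 (2012).

[9] Submodular and strongly submodular functions and diversities. arXiv:2608.11468 (2026).

[10] M. Li, P. Vitányi. *An Introduction to Kolmogorov Complexity and Its Applications*, 4th ed., Chapter 3. Springer, 2019.

[11] D. Hammer, A. Romashchenko, A. Shen, N. Vereshchagin. Inequalities for Shannon entropy and Kolmogorov complexity. *J. Comput. Syst. Sci.* 60 (2000).

[12] B. Applebaum, B. Arkis. On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate. TCC 2018.

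[13] J. Lindenstrauss, A. Pełczyński. Absolutely summing operators in $\mathcal L_p$-spaces and their applications. *Studia Math.* 29 (1968).

[14] M. Mendel, A. Naor. Metric cotype. *Ann. of Math.* 168 (2008).

[15] T. Haettel, D. Kielak, P. Schwer. The 6-strand braid group is CAT(0). *Geom. Dedicata* 182 (2016).

[16] J. Chalopin, V. Chepoi, H. Hirai, D. Osajda. Weakly modular graphs and nonpositive curvature. *Mem. Amer. Math. Soc.* 268 (2020).

[17] M. Braverman, S. Garg, A. Schvartzman. Coding in undirected graphs is either very helpful or not helpful at all. ITCS 2017.
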